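\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\ve}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\M}{\overline{\mathcal M}}
\newcommand{\PP}{\mathbb P}
\newcommand{\KK}{\mathbb K}
\newcommand{\OO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\eu}{\mathbf e}
\newcommand{\one}{\mathbf 1}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\red}{\mathrm{red}}

\title{\bf Triple Hodge integrals of K3 surfaces.\\ From the Givental group to the refined Katz--Klemm--Vafa formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
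We compute the triple Hodge integrals with the Calabi--Yau condition over the moduli spaces of stable maps to a K3 surface, in all genera and all primitive classes. Their generating function is the inverse of the product of three theta functions and the discriminant. When one weight vanishes, this is the Katz--Klemm--Vafa formula. We also compute the refined Gromov--Witten invariants of the local rational elliptic surface in the section classes, and obtain the elliptic genus of the E-string. The proof combines a vanishing property of the triple Hodge integrals of a point with a residue identity for Givental's graph sums.
\end{abstract}

{\small\bf MSC 2020 Primary: 14N35, 14J28; Secondary: 37K10, 53D45.}

\tableofcontents

\section{Introduction}

Let $\Lambda_g^\vee(\ve)=\ve^g-\lambda_1\ve^{g-1}+\dots+(-1)^g\lambda_g$. Among all products of Hodge classes, the class
\begin{equation}\label{CY}
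\Lambda^\vee_g(\ve_1)\Lambda^\vee_g(\ve_2)\Lambda^\vee_g(\ve_3),\qquad \ve_1+\ve_2+\ve_3=0,
\end{equation}
has a special place. Its integrals over the moduli spaces of curves form the topological vertex. Alexandrov \cite{Ale} proved that the operators inserting it are the only rank one Givental operators which, after a linear change of variables, belong to the Heisenberg--Virasoro symmetry group of the KP hierarchy. These results concern the Gromov--Witten theory of a point. It is natural to ask what the class (\ref{CY}) computes for a compact target.

The basic case is a K3 surface $S$, because (\ref{CY}) then describes the equivariant Calabi--Yau fivefold $S\times\mathbb C^3$. Let $\beta_h$ be a primitive effective class with $\beta_h^2=2h-2$, and put
\[
\Theta(\ve)=(e^{\ve/2}-e^{-\ve/2})\prod_{n\ge1}\frac{(1-q^ne^{\ve})(1-q^ne^{-\ve})}{(1-q^n)^2},\qquad
\Delta=q\prod_{n\geq1}(1-q^n)^{24}.
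\]
Our main result, Theorem \ref{thK3}, states that for $\ve_1+\ve_2+\ve_3=0$
\begin{equation}\label{main}
\sum_{g,h\ge0}q^{h-1}\int_{[\M_g(S,\beta_h)]^{\red}}\frac{\Lambda^\vee_g(\ve_1)\Lambda^\vee_g(\ve_2)\Lambda^\vee_g(\ve_3)}{\ve_1\ve_2\ve_3}
=\frac1{\Theta(\ve_1)\Theta(\ve_2)\Theta(\ve_3)\,\Delta}.
\end{equation}
The genus $g$ term is homogeneous of degree $2g-3$, so no genus parameter is needed. The term $g=0$ is the Yau--Zaslow formula, proved by Bryan and Leung \cite{BL}. The residue at $\ve_3=0$ is the formula of Katz, Klemm and Vafa \cite{KKV} for the $\lambda_g$-integrals, proved in \cite{MPT} for primitive classes and in \cite{PT} for all classes. Our proof uses only the Yau--Zaslow formula as input, so it also gives a new proof of the primitive Katz--Klemm--Vafa formula.

Identity (\ref{main}) is the one predicted by M-theory. Brini and Schuler \cite{BS} conjectured that the equivariant Gromov--Witten theory of a Calabi--Yau fivefold $X\times\mathbb C^2$ coincides with the K-theoretic stable pair theory of $X$. Further conjectures for fivefolds are due to Schuler \cite{Sch} and to Giacchetto, Pandharipande and Schuler \cite{GPS}. For $X=S\times \mathbb C$ the sheaf side is known \cite{KY,Tho}: the right hand side of (\ref{main}) is, up to normalization, the $\chi_y$-specialization of the Kawai--Yoshioka series. The cases established in \cite{BS,Sch} require a vanishing weight or pairs of opposite weights, so that the number of Hodge classes drops. To our knowledge, (\ref{main}) has not been proved before for general weights.

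Degeneration expresses the left hand side of (\ref{main}) through the invariants of $\PP^1\times E$, where $E$ is an elliptic curve, and of the rational elliptic surface. Theorem \ref{thE} evaluates the former. Theorem \ref{thR} shows that the latter are odd under $\ve_2\mapsto-\ve_2$. This reflection and the permutations of the three weights generate an infinite group, and invariance under this group forces (\ref{main}). Both auxiliary theorems come from the behavior of a Givental graph sum at a point where one vertex degenerates. For the rational elliptic surface this vertex carries exactly the class (\ref{CY}), and the determinantal formula behind its KP integrability shows that the singularity has a gap.

Several of the ideas that we use have a history. Gap conditions for refined invariants go back to the physics literature \cite{HK}, and their leading term for local $\PP^2$ was found in \cite{BS}. A gap for the triple Hodge integrals of a point appears in \cite{LYZZ}. Unrefined conifold gaps were proved in \cite{Bri,FCCZ,xy}, in the last paper by means of the $x-y$ swap. The passage from a surface to its canonical bundle by a Laplace transform is due to \cite{CG}, see also \cite{Dub,IMM}. The view of the partition function as a wave function is taken from \cite{ABK,CI}.

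In Section \ref{S2} we set up the graph sums and prove the gap. Section \ref{S3} treats $\PP^1\times E$, and Section \ref{S4} treats the rational elliptic surface. In Section \ref{S5} we prove (\ref{main}).

\section{Givental graph sums and the gap}\label{S2}

We work over an algebraically closed field $\KK$ of characteristic zero that contains the equivariant parameters. These are independent variables, subject only to the stated Calabi--Yau relation. For a line bundle $L$ on the target, scaled with weight $\ve$, let $\eu(L,\ve)$ be the equivariant Euler class of $-R\pi_*f^*L$. Thus
\[
\eu(\OO,\ve)=\Lambda_g^\vee(\ve)/\ve=\ve^{g-1}\Lambda_g(-1/\ve),\qquad \Lambda_g(u)=\textstyle\sum_i u^i\lambda_i .
\]
We also put
\[
\gamma(z)=\exp\Big(\sum_{k\ge1}\frac{B_{2k}z^{2k-1}}{2k(2k-1)}\Big),\qquad \cS(z)=\frac{e^{z/2}-e^{-z/2}}{z}.
\]

\subsection{Graph sums}

We write the dilaton shifted times as $T(z)=\sum T_kz^k$, so the origin is $T=-z$. For $T\in z\KK[\![z]\!]$ with $T_1\neq0$, let $\langle\varphi_1,\dots,\varphi_n\rangle_g[T]$ be the correlators of a point at $T$, possibly with Hodge classes inserted. They are homogeneous of degree $2-2g-n$ in $T$.

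Let $(V,\eta)$ be an $N$-dimensional space with a nondegenerate symmetric form, and let $\zeta\in V$. Consider $N$ linear maps $r_i(z,\cdot)\colon V\to\KK[\![z]\!]$ such that
\begin{equation}\label{unit}
\sum_i r_i(-z,v)\,r_i(z,v')=\eta(v,v'),\qquad r_i(0,\zeta)\neq0 .
\end{equation}
They are the components of $R^{-1}(z)$ in a normalized canonical frame. Givental's formula \cite{Giv} assigns to them a cohomological field theory (CohFT) with unit $\zeta$. It is a sum over stable graphs whose vertices are labeled by the indices $i$. A vertex labeled $i$ carries the theory of a point at $T=-z\,r_i(z,\zeta)$. A leg with the vector $v$ contributes $r_i(\psi,v)$, and an edge contributes
\begin{equation}\label{edge}
E_{ij}(\psi,\psi')=\frac{\delta_{ij}-\sum_a r_i(\psi,e_a)\,r_j(\psi',e^a)}{\psi+\psi'},
\end{equation}
where $e_a,e^a$ are $\eta$-dual bases. Every semisimple CohFT with flat unit has this form, and in the homogeneous case $r$ is fixed by homogeneity \cite{Tel}. We use three standard properties \cite{Giv,Tel}.

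\begin{itemize}
\item[(a)] Replacing $r_i$ by $\gamma(z/\ve)\,r_i$ is the same as inserting $\Lambda(-1/\ve)$ at all vertices labeled $i$. This is Mumford's formula.
\item[(b)] Let $r$ depend on a parameter $t$, with $\eta$ and $\zeta$ constant. Suppose that $(-z\p_t+\p_tW_i)\,r_i(z,v)=r_i(z,Av)$, where $W_i$ and $A$ do not depend on $z$. Then differentiating a correlator with constant insertions in $t$ adds the insertion $A\zeta$.
\item[(c)] The product with another CohFT with flat unit is given by the same graph sum, with this CohFT at the vertices and its copairing on the edges.
\end{itemize}

\subsection{Triple Hodge integrals of a point}

In this subsection $\ve_1+\ve_2+\kappa=0$, and the correlators include the class $\Lambda(-1/\ve_1)\Lambda(-1/\ve_2)\Lambda(-1/\kappa)$. Put
\[
T^\circ=\kappa-\frac{\kappa}{1-z/\kappa},\qquad
C_g(k_1,\dots,k_n)=\Big\langle\frac1{1-k_1\psi/\kappa},\dots,\frac1{1-k_n\psi/\kappa}\Big\rangle_g[T^\circ],
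\]
and write $C_g$ if $n=0$. Define $b_g=b_g(\ve_1,\ve_2)$ by
\[
\frac1{4\sinh(\ve_1v/2)\sinh(\ve_2v/2)}=\sum_{g\ge0}b_g\,v^{2g-2}.
\]
All $b_g$ are odd in $\ve_2$.

\begin{lemma}\label{lemgap}
If $n\ge1$, all $k_j\geq1$ and $\sum k_j<2g-2+n$, then $C_g(k_1,\dots,k_n)=0$. For $g\ge2$,
\[
(-\ve_1\ve_2\kappa^3)^{g-1}C_g=(2g-3)!\,b_g .
\]
\end{lemma}

\begin{proof}
Consider the topological recursion on $\PP^1$ for the pair of functions
\[
X(w)=-\ve_1\log w-\ve_2\log(w-1),\qquad y(w)=w.
\]
The only critical point of $X$ is $w_*=-\ve_1/\kappa$, and $X''(w_*)=-\kappa^3/(\ve_1\ve_2)$. We use two known expressions for the differentials $\omega_{g,n}$.

By \cite{Eyn,DOSS}, they are Hodge integrals whose $R$-matrix and shift are the Laplace transforms of $dX/(w-w_*)$ and $dy$. Both transforms are beta integrals. The first gives $\gamma(z/\ve_1)\gamma(z/\ve_2)\gamma(z/\kappa)$, and the second has the extra factor $(1-z/\kappa)^{-1}$. Therefore
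\begin{equation}\label{DOSS}
\omega_{g,n}=\Big(\frac{-\kappa^3}{\ve_1\ve_2}\Big)^{g-1}\sum_{d_1,\dots,d_n}\langle\psi^{d_1},\dots,\psi^{d_n}\rangle_g[T^\circ]\prod_j\big(-d\xi_{d_j}(w_j)\big),\qquad \xi_d=(-\p_X)^d\frac1{w-w_*}.
\end{equation}
By \cite[Section 3.1]{ABDKS}, $\omega_{g,n}$ is also the coefficient of $\hbar^{2g-2+n}$ in
\begin{equation}\label{swap}
\prod_j\Big(\sum_{m\ge0}\big(-d_j\tfrac1{dX_j}\big)^m[v_j^m]\,e^{v_j(\cS(v_j\hbar\p_{w_j})\widehat X_j-X_j)}\Big)\,
(-1)^{n-1}\sum_{\sigma}\prod_j\frac{dw_j}{w_j-w_{\sigma(j)}+\frac\hbar2(v_j+v_{\sigma(j)})}.
\end{equation}
Here $\sigma$ runs over the $n$-cycles, and
\[
\widehat X=-\ve_1\,\cS(\hbar\p_w/\ve_1)^{-1}\log w-\ve_2\,\cS(\hbar\p_w/\ve_2)^{-1}\log(w-1).
\]

Rescale all $w_j$ by $\lambda$. This multiplies $\omega_{g,n}$ by $\lambda^{-(2g-2+n)}$ and moves the singular point $1$ of $X$ to $1/\lambda$. At generic $w_j$, expression (\ref{swap}) has a finite limit as this point tends to $0$. Hence the expansion of $\omega_{g,n}$ at infinity in the local coordinates $e^{-X_j/\kappa}$ starts in total degree at least $2g-2+n$. By Lagrange inversion, $\xi_0=\sum_{k\ge1}c_ke^{-kX/\kappa}$ with $c_k=\pm\binom{-k\ve_2/\kappa-1}{k-1}\neq0$. By (\ref{DOSS}), the coefficients of the expansion are nonzero multiples of the $C_g(k_1,\dots,k_n)$. This proves the first claim.

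Let $g\ge2$. By homogeneity $\langle T^\circ\rangle_g[T^\circ]=(2-2g)C_g$. Since $C_g(1)=0$, this gives $\kappa\langle1\rangle_g[T^\circ]=(2-2g)C_g$. The functions $\xi_d$ with $d\ge1$ vanish at $0$ and at $\infty$, so (\ref{DOSS}) yields
\begin{equation}\label{int1}
\int_\infty^0\omega_{g,1}=\frac{2g-2}{\ve_1}\Big(\frac{-\kappa^3}{\ve_1\ve_2}\Big)^{g-1}C_g .
\end{equation}
Let us compute the same integral from (\ref{swap}). Write $\cS(v/\ve_1)^{-1}=\sum A_gv^{2g}$ and $\cS(v/\ve_2)^{-1}=\sum A'_gv^{2g}$. Then
\[
\chi:=\widehat X-X=\sum_{g\ge1}(2g-1)!\,\hbar^{2g}\Big(\frac{\ve_1A_g}{w^{2g}}+\frac{\ve_2A'_g}{(w-1)^{2g}}\Big).
\]
The primitive of $\sum_{g\geq1}\hbar^{2g}\omega_{g,1}$ that vanishes at infinity is
\[
\Phi=\int_\infty^w\chi\,dw-\frac{\chi^2}{2X'}+\p_X(\text{a rational function}).
\]
It is regular at $w=0$, so
\[
-\ve_1\Phi(0)=\operatorname*{Res}_{w=0}\Phi\,dX=\operatorname*{Res}_{w=0}\Big(dX\int_\infty^w\chi\,dw-\frac{\chi^2}2\,dw\Big).
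\]
At order $\hbar^{2g}$ the first term gives $-\ve_1\ve_2(2g-2)!\,(A_g+A_g')$. The second gives $-\ve_1\ve_2(2g-2)!$ times the sum of $A_{g_1}A'_{g_2}$ over $g_1+g_2=g$ with $g_1,g_2\ge1$. Thus the integral (\ref{int1}) equals $\ve_2(2g-2)!\,(\ve_1\ve_2)^{1-2g}b_g$, which is the second claim.
\end{proof}

\subsection{Conifold points}

Let $r$ be defined over $\KK[\![x]\!]$, and let $\kappa\in\KK^*$. Denote by $\cN$ the space of series $\sum_{k\ge1}c_k(x)\phi_k$, where $c_k\in\KK[\![x]\!]$ and
\[
\phi_k=\frac{x^k}{1-kz/\kappa}.
\]
We call $x=0$ a \emph{conifold point of weight $\kappa$} if one component has the form $r_0=\gamma(z/\kappa)\,\tilde r$ and the following conditions hold:
\begin{itemize}
\item $\tilde r(z,v)\in\KK[\![x]\!]+\cN$ for all $v$, and $\tilde r(z,\zeta)\in\cN$;
\item $\tilde r(0,\zeta)$ has a simple zero at $x=0$, and $r_i(0,\zeta)$ is invertible in $\KK[\![x]\!]$ for $i\ne0$.
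\end{itemize}
By (a), we may replace $r_0$ by $\tilde r$ if we insert $\Lambda(-1/\kappa)$ at the vertices labeled $0$. We always do so. These vertices are then placed at
\begin{equation}\label{backgr}
T=-z\,\tilde r(z,\zeta)=\Pi-\sum_{k\ge1}s_k\phi_k,\qquad \Pi=T|_{z=\infty}=\sum_k s_kx^k,
\end{equation}
where $s_k\in\KK[\![x]\!]$ and $s_1$ is invertible. The other vertices are regular at $x=0$.

\begin{lemma}\label{lemedge}
At a conifold point, each edge term lies in $\cN$ as a function of every half-edge attached to a vertex labeled $0$.
\end{lemma}

\begin{proof}
By (\ref{unit}), the numerator of $E_{0j}(z,z')$ vanishes at $z=-z'$. Subtract this value, and use
\[
\frac{\phi_k(z)-\phi_k(-z')}{z+z'}=\frac{k}{\kappa+kz'}\,\phi_k(z).
\]
We get $E_{0j}=\sum_k\phi_k(z)g_k(z')$ with $g_k\in\KK[\![x,z']\!]$. If $j=0$, then $(\kappa+kz')g_k\in\KK[\![x]\!]+\cN$. Since $E_{00}$ is symmetric, $g_k$ has no pole at $z'=-\kappa/k$. Hence $g_k\in\cN$.
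\end{proof}

\begin{proposition}\label{propgap}
Let $x=0$ be a conifold point of weight $\kappa=-\ve_1-\ve_2$. Multiply the CohFT by $\eu(\OO,\ve_1)\eu(\OO,\ve_2)$, and let $F_g$ be its integral over $\M_g$, $g\ge2$. Then
\[
F_g\in(2g-3)!\,b_g\,(-\kappa\Pi^2)^{1-g}+\KK[\![x]\!].
\]
\end{proposition}

\begin{proof}
Extract the factor $(\ve_1\ve_2)^{g-1}$. The vertices labeled $0$ then carry the class of Lemma \ref{lemgap}. Write (\ref{backgr}) as $T=(\Pi/\kappa)T^\circ+\sum d_k\phi_k$, where $d_1=\Pi/x-s_1=O(x)$ and $d_k=-s_k$ for $k\geq2$. Expand these vertices in a Taylor series around $(\Pi/\kappa)T^\circ$. The series converges $x$-adically, because $d_kx^k/\Pi=O(x)$.

By Lemma \ref{lemedge}, all the resulting correlators have the form
\[
\langle\phi_{k_1},\dots,\phi_{k_n}\rangle_h[(\Pi/\kappa)T^\circ]=(\Pi/\kappa)^{2-2h-n}\,x^{\sum k_j}\,C_h(k_1,\dots,k_n).
\]
By Lemma \ref{lemgap} they are regular at $x=0$ if $n\ge1$. The case $n=0$ occurs only for the graph with no edges, and it gives the stated term.
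\end{proof}

\section{The product with an elliptic curve}\label{S3}

\subsection{Descendant potential of the elliptic curve}

Let $p\in H^2(E)$ be the point class. Denote by $T_k$, $P_k$, $\theta_k$, $\bar\theta_k$ the descendant times of $1$, of $p$ and of a symplectic basis of $H^1(E)$, where $T_k$ are dilaton shifted. For a collection of functions $X=(X_k(T))_{k\geq0}$ define its \emph{lift}
\[
F[X]=\sum_kP_kX_k+\sum_{k,l}\theta_k\bar\theta_l\,\frac{\p X_k}{\p T_l}.
\]
Introduce the Borel transforms $\widehat T(v)=\sum T_kv^k/k!$, similarly $\widehat\theta$ and $\widehat{\bar\theta}$, and $\widehat P(v)=\sum P_kv^{k+1}/(k+1)!$. Let $v(y)$ solve $\widehat T(v)+y=0$.

For a partition $\lambda$ define $p_m(\lambda)$ by
\[
\sum_{i\geq1}e^{z(\lambda_i-i+1/2)}=\frac1z+\sum_{m\ge1}p_m(\lambda)\frac{z^m}{m!},
\]
and let $\langle\cdot\rangle_q$ be the normalized average over partitions with the weight $q^{|\lambda|}$. By \cite{BO},
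\begin{equation}\label{BO}
\frac1z+\sum_{m\geq1}\langle p_m\rangle_q\frac{z^m}{m!}=\frac1{\Theta(z)} .
\end{equation}
With $F_0^{\pt}$ the genus zero potential of a point, put
\[
X^\lambda_k=\hbar^{-2}\,\frac{\p F_0^{\pt}}{\p T_k}+\sum_{m\ge1}\hbar^{m-1}p_m(\lambda)\,[y^m]\frac{v(y)^{k+1}}{(k+1)!}.
\]
The next lemma restates the results of Okounkov and Pandharipande. A closed formula for this potential was also given in \cite{Bur}.

\begin{lemma}\label{lemE}
The descendant partition function of $E$, normalized to be $1$ at the origin, equals $\langle\exp F[X^\lambda]\rangle_q$.
\end{lemma}

\begin{proof}
The term with $\hbar^{-2}$ is the genus zero potential of $E$. The rest of $F[X^\lambda]$ is the sum of $\hbar^{m-1}p_m(\lambda)[y^m]f(y)$, where
\[
f(y)=\big(\widehat P-\widehat\theta\,\widehat{\bar\theta}/\widehat T'\big)(v(y)).
\]
In the stationary sector, where $\widehat T=-v$ and $\theta=\bar\theta=0$, the lemma is the Gromov--Witten/Hurwitz correspondence \cite{OP1}.

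The constraints of \cite{OP2} determine the theory from this sector. In Borel variables they say that the partition function, with its genus zero part removed, is annihilated by the following vector fields. Here $\xi=v^{k+1}$ with $k\ge-1$, the parameter $\varsigma$ is odd, and $\widehat P$ is taken modulo constants:
\begin{gather*}
\delta(\widehat T,\widehat P,\widehat\theta,\widehat{\bar\theta})=(\xi\widehat T',\,\xi\widehat P',\,(\xi\widehat\theta)',\,\xi\widehat{\bar\theta}{}'),\\
\delta(\widehat\theta,\widehat P)=\varsigma\,(\xi\widehat T',\,\xi\widehat{\bar\theta}),\qquad
\delta(\widehat{\bar\theta},\widehat P)=\varsigma\,(\xi\widehat T',\,-\xi\widehat\theta).
\end{gather*}
Each of them preserves $f(y)$ up to an additive constant.
\end{proof}

When $E$ is placed at the vertices of a graph sum as in (c), the edges act by the exponential of
\[
\mathcal E=\sum_{I,J}E^{IJ}\Big(\frac{\p^2}{\p P_I\p T_J}+\frac{\p^2}{\p\theta_I\p\bar\theta_J}\Big).
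\]
Here $I$ and $J$ combine the vertex label and the descendant index, and $E^{IJ}$ are the coefficients of (\ref{edge}) multiplied by $\hbar^2$. The relative sign of the two terms is the one that gives $\chi(E)=0$ for a loop at a genus zero vertex.

\begin{lemma}\label{lemtree}
We have $e^{\mathcal E}e^{F[X]}=e^{F[X^{\rm tree}]}$. Here $X^{\rm tree}$ is the sum over rooted trees in which every vertex carries a derivative of $X$, with one outgoing half-edge of class $p$ and incoming half-edges of class $1$.
\end{lemma}

\begin{proof}
Direct differentiation gives $\mathcal EF[X]=0$ and $e^{-F[X]}\mathcal Ee^{F[X]}=F[\dot X]$, where $\dot X_K=\sum E^{IJ}X_I\,\p X_K/\p T_J$. So $e^{s\mathcal E}$ acts on $X$ by the flow $\p_sX=\dot X$, whose solution is the sum over rooted trees.
\end{proof}

\subsection{The resolved conifold}

Let a torus act on $\OO(-1)\oplus\OO(-1)\to\PP^1$ with the tangent weights $(\ve_0,\ve_1,\ve_2)$ at $0$ and $(-\ve_0,\ve_1+\ve_0,\ve_2+\ve_0)$ at $\infty$. Put $\kappa=\ve_0+\ve_1+\ve_2$, and let $H$ be the lift of the hyperplane class that vanishes at $0$. The mirror map is trivial, and the mirror potential is
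\[
W=x_1+x_2+x_3+x_4-\ve_0\log x_1-\ve_1\log x_3-\ve_2\log x_4,\qquad x_1x_2=Q\,x_3x_4 .
\]
By the toric mirror theorem \cite{Giv,Iri}, the equivariant CohFT is the graph sum in which $e^{-W_i/z}r_i(z,1)$ are the stationary phase expansions of
\[
(2\pi z)^{-3/2}\int e^{-W/z}\,d\log x_1\,d\log x_3\,d\log x_4 .
\]
The insertion of $H$ corresponds to $-zQ\p_Q$. The two critical points solve
\begin{equation}\label{crit}
x_2(x_2+\ve_0)=Q(\ve_1-x_2)(\ve_2-x_2).
\end{equation}
The coefficients of $r_i$ are algebraic functions of $Q$. They are regular, with $r_i(0,1)\neq0$, except at the two branch points of (\ref{crit}) and at $Q=1$, where one root goes to infinity. In particular they are regular at $Q=\infty$, which is the large radius point of the flop.

\begin{lemma}\label{lemcon}
With $x=Q-1$, the point $x=0$ is a conifold point of weight $\kappa$. Moreover, $\Pi=A\log Q$ and $\tilde r(\infty,H)=A$, where $A^2=-1/\kappa$.
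\end{lemma}

\begin{proof}
Substitute $x_1=Qw$, $x_3=w(\xi-1)$, $x_4=w(\eta-1)$. Then
\[
W=w(x+\xi\eta)-\kappa\log w-\ve_1\log(\xi-1)-\ve_2\log(\eta-1)-\ve_0\log Q .
\]
The escaping critical point has $w\sim\kappa/x$ and $\xi,\eta=O(x)$. So, $x$-adically, we may compute its contribution by expanding around $\xi=\eta=0$. We integrate over $\xi$ and $\eta$, and then over $w$. Up to a constant shift of $W_0$, the result is
\[
e^{-W_0/z}r_0(z,1)=A\,\gamma(z/\kappa)\,Q^{\ve_0/z}x^{-\kappa/z}\sum_{n\ge0}\frac{x^{n+1}\prod_{j=1}^n(\ve_1-jz)(\ve_2-jz)}{n!\,z^n\prod_{j=1}^{n+1}(\kappa-jz)} .
\]
Here $W_0-\kappa\log x\in x\KK[\![x]\!]$. Thus the coefficient of $x^n$ in $\tilde r(z,1)$ is rational in $z$ and vanishes at infinity. It has no pole at $z=0$, since $r_0$ is a power series in $z$. Its other poles are simple and lie at $z=\kappa/j$ with $j\le n$. Hence $\tilde r(z,1)\in\cN$, and the behavior at $z=\infty$ gives $\Pi=A\log(1+x)$.

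Finally, $\tilde r(z,H)=Q(\p_xW_0-z\p_x)\tilde r(z,1)$. Since $(\kappa/x-z\p_x)\phi_k=\kappa x^{k-1}$, this lies in $\KK[\![x]\!]+\cN$. Its value at $z=\infty$ is $Q\p_Q\Pi=A$.
\end{proof}

Let $\ve_3=-\kappa$. Using the torus action on $\PP^1$, define
\[
\mathsf R_g(Q)=\sum_{d\ge1,\,n\ge0}Q^dq^n\int_{[\M_{g,1}(\PP^1\times E,(d,n))]^{\vir}}\mathrm{ev}^*(Hp)\;\eu(\OO(-1),\ve_1)\,\eu(\OO(-1),\ve_2)\,\eu(\OO,\ve_3).
\]

\begin{theorem}\label{thE}
If $\ve_0+\ve_1+\ve_2+\ve_3=0$, then
\[
\sum_{g\ge0}\mathsf R_g(Q)=\sum_{d\ge1}\frac{Q^d}{d\,\Theta(d\ve_3)} .
\]
\end{theorem}

\begin{proof}
In genus zero this is the multiple cover formula, so let $g\ge1$ and $m=2g-1$. We use the product formula \cite{Beh} and properties (a) and (c). Up to its constant term, $\mathsf R_g$ is $\ve_3^{g-1}$ times the graph sum for the maps $\gamma(z/\kappa)^{-1}r_i$, with the untwisted theory of $E$ at the vertices. Ancestors and descendants of $E$ coincide, since $E$ contains no rational curves.

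\emph{Poles.} Each coefficient of $\mathsf R_g$ in $q$ is rational in $Q$ and bounded at infinity. Its poles lie at $Q=1$ and at the branch points of (\ref{crit}). On the other hand, the moduli spaces are proper. So $\ve_3\mathsf R_g$ is a polynomial of degree $2g$ in $\ve_0,\ve_1,\ve_2$, with coefficients that are series in $Q$. By interpolation these coefficients are rational functions, so the poles do not depend on the weights. Both branch points move with the weights. Hence $Q=1$ is the only pole.

\emph{Polar part.} By Lemmas \ref{lemE} and \ref{lemtree}, the graph sum is an average over two partitions, one for each label, of a sum over rooted trees. By Lemmas \ref{lemedge} and \ref{lemcon}, a vertex labeled $0$ has incoming insertions in $\cN$. Its outgoing insertion also lies in $\cN$, except for the additional term $Ap$ at the root.

Put $w=xe^{v/\kappa}$. The Borel transform of $\phi_k$ is $w^k$, and (\ref{backgr}) becomes $\widehat T=\Pi-\sum s_kw^k$. Hence $w(y)$ is $\Pi+y$ times an invertible power series in $\Pi+y$, with coefficients in $\KK[s_1^{-1},s_2,\dots]$. Incoming insertions act as derivatives in the $s_k$ at fixed $\Pi$. The outgoing insertion $\phi_k\,p$ has $\widehat P=\kappa(w^k-x^k)/k$, and the outgoing insertion $p$ has $\widehat P=v=\kappa\log(w/x)$.

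A genus zero vertex with two incoming insertions $\phi_k,\phi_l$ equals $-\widehat P'w^{k+l}/\widehat T'$ at $y=0$. This is regular at $x=0$, and so are its derivatives in the $s_k$. In the terms $[y^j]\widehat P(v(y))$ with $j\geq1$, the only singularity comes from the summand $\kappa\log(\Pi+y)$ of $v$. Any incoming insertion kills this summand. So only the tree with one vertex is singular, and
\[
\mathsf R_g=\ve_3^{g-1}\,\frac{A\kappa\,\langle p_m\rangle_q}{m\,\Pi^m}+O(1)=-\frac{\ve_3^m\langle p_m\rangle_q}{m\,(\log Q)^m}+O(1).
\]
The rational function $\sum_{d\ge1}d^{m-1}Q^d$ equals $-(m-1)!\,(\log Q)^{-m}+O(1)$ at $Q=1$. It has no other pole, is bounded at infinity and vanishes at $0$. Therefore
\[
\mathsf R_g=\frac{\ve_3^m\langle p_m\rangle_q}{m!}\sum_{d\geq1} d^{m-1}Q^d,
\]
and the theorem follows from (\ref{BO}).
\end{proof}

\section{The rational elliptic surface}\label{S4}

Let $R$ be the blowup of $\PP^2$ at the base points of a general pencil of cubics. Its first Chern class $c_1$ is the class $f$ of a fiber, so $c_1$ is nef and $c_1^2=0$. For $\kappa=-\ve_1-\ve_2$ define
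\[
N_{g,\beta}(\ve_1,\ve_2)=\int_{[\M_g(R,\beta)]^{\vir}}\eu(\OO,\ve_1)\,\eu(\OO,\ve_2)\,\eu(K_R,\kappa).
\]
These are the refined invariants of $K_R$ in the sense of \cite{BS}.

\subsection{Laplace transform}

Let $(\cdot,\cdot)$ be the Poincar\'e pairing on $V=H^*(R)$, and let $\one$ and $\pt$ be the unit and the point class. Let $\mu$ act as $-1,0,1$ on $H^0,H^2,H^4$, and let $U$ be the small quantum multiplication by $c_1$.

Let $L$ be the class of a line and $E_1,\dots,E_9$ the exceptional curves. For $\beta=aL-\sum m_jE_j$ write $Q^\beta=Q_L^a\prod Q_j^{m_j}$. There are finitely many effective classes with given $a$ and $c_1\cdot\beta$. So every series over the classes with fixed $c_1\cdot\beta$ lies in $\mathbb C(\ve_1,\ve_2)[Q_j^{\pm1}][\![Q_L]\!]$. We take for $\KK$ the algebraic closure of the fraction field of this ring.

\begin{lemma}
The operator $U$ has twelve distinct eigenvalues.
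\end{lemma}

\begin{proof}
We follow \cite{Bay}. By \cite{GP}, the only classes with some $m_j<0$ that contribute to the quantum product are the $E_j$, and the classes $aL$ have the invariants of $\PP^2$. Thus $U=-\sum_j Q_j^{-1}\mathrm{pr}_j+U'$, where $\mathrm{pr}_j$ is the projection onto $E_j$ and $U'$ is a power series in $Q_L$ and the $Q_j$. Let $Q_j\to0$ along a general ray. Then nine eigenvalues behave as $-1/Q_j$, and the other three tend to the distinct eigenvalues for $\PP^2$.
\end{proof}

Denote the eigenvalues by $u_i$, and the normalized idempotents by $f_i$. By \cite{Tel}, the CohFT of $R$ is the graph sum for certain maps $\rho_i(z,v)=\sum_k\rho_{ik}(v)z^k$ with $\rho_{i0}(v)=(f_i,v)$. Note that $(f_i,\one)\ne0$. Homogeneity says that $\varphi_i(v)=e^{-wu_i/z}\rho_i(z/w,v)$ satisfies
\begin{equation}\label{homog}
-zw\p_w\varphi_i(v)=w\,\varphi_i(Uv)+z\,\varphi_i(\mu v).
\end{equation}
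Its first two orders give $\rho_{i1}(f_i)=\sum_{j\ne i}(f_i,\mu f_j)(f_j,\mu f_i)/(u_i-u_j)$. Therefore
\begin{equation}\label{trace}
\sum_i\rho_{i1}(f_i)=0.
\end{equation}

Let $u$ be a new variable, and put
\[
x_i=u+u_i,\qquad W_i=\kappa-\kappa\log\kappa+\kappa\log x_i,\qquad G=(u+U)^{-1}.
\]
Define $Y_i(v)$ and $I_i$ by the stationary phase expansions
\begin{align*}
e^{-W_i/z}\,Y_i(v)&=\frac1{\sqrt{2\pi z}}\int w^{\kappa/z}e^{-wu/z}\,\varphi_i(v)\,\frac{dw}w,\\
e^{-W_i/z}\,I_i&=\frac1{\sqrt{2\pi z}}\int w^{\kappa/z-1}e^{-wu/z}\,\varphi_i(\one)\,\frac{dw}w .
\end{align*}
Explicitly,
\begin{equation}\label{Yexp}
Y_i(v)=\frac{\gamma(z/\kappa)}{\sqrt\kappa}\sum_{k\ge0}\frac{\rho_{ik}(v)\,z^kx_i^k}{\prod_{j=1}^k(\kappa-jz)},\qquad
I_i=\frac{\gamma(z/\kappa)}{\sqrt\kappa}\sum_{k\ge0}\frac{\rho_{ik}(\one)\,z^kx_i^{k+1}}{\prod_{j=1}^{k+1}(\kappa-jz)} .
\end{equation}
Let $D=-z\p_u+\kappa/x_i$. This operator inserts the factor $w$ in the integrals. Integrating by parts with (\ref{homog}), we get
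\begin{equation}\label{ODE}
DI_i=Y_i(\one),\qquad \kappa I_i=Y_i(u\one+c_1),\qquad DY_i(v)=Y_i\big((\kappa-z\mu)Gv\big).
\end{equation}

\begin{lemma}\label{lemLap}
Let $e=\kappa-c_1$. There is a series $t=\log u+O(u^{-2})$, independent of $\kappa$, with the following property. The CohFT of $R$ twisted by $\eu(K_R,\kappa)$, taken at the point $te$, is a graph sum with the canonical coordinates $W_i$ and with $r_i(z,1)=I_i$.
\end{lemma}

\begin{proof}
This is the argument of Coates and Givental \cite{CG}, combined with \cite{Tel}. Let $L_\sigma(z)=1+O(1/z)$ be the fundamental solution for $R$ at $\sigma\in V$, so that $-z\p_aL_\sigma v=L_\sigma(a\star v)$. Let $L^{\rm tw}$ be its analog for the twisted theory. Write $L_0\one=\sum Q^\beta J_\beta$, and let $\widehat\Gamma$ be the Stirling expansion of $(2\pi z)^{-1/2}z^{e/z}\,\Gamma(e/z)$. By the divisor equation,
\begin{equation}\label{Lef}
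\frac1{\sqrt{2\pi z}}\int w^{\kappa/z}e^{-wu/z}L_{c_1\log w}\one\,\frac{dw}w=\widehat\Gamma\, I,\qquad
I=u^{-e/z}\sum_\beta \frac{Q^\beta J_\beta}{u^{c_1\cdot\beta}}\prod_{j=0}^{c_1\cdot\beta-1}(e+jz).
\end{equation}
The series $J_\beta$ is homogeneous of degree $-c_1\cdot\beta$. For $\beta\neq0$ it is $O(z^{-2})$, and it vanishes if $c_1\cdot\beta=0$. Hence $I=1-te/z+O(z^{-2})$ with $t$ as stated. By the quantum Lefschetz theorem \cite{CG,CCIT}, $I=L^{\rm tw}_{te}1$.

The variable $u$ can be absorbed in the Novikov variables. So we may put $u=\kappa$ and work modulo an arbitrary power of $1/\kappa$. Up to a scalar factor, $\widehat\Gamma u^{-e/z}$ is then $1+O(1/\kappa)$.

By the quantum Riemann--Roch theorem \cite{CG}, $\widehat\Gamma$ identifies the Lagrangian cones and the descendant potentials of the two theories. So there is a point $\sigma$, infinitesimal apart from its unit component, for which $M=L_\sigma^{-1}\widehat\Gamma L_{te}^{\rm tw}$ is a power series in $z$. The two ancestor theories differ by the action of $M$. Thus the twisted theory is the graph sum for $r_i=\rho_{i,\sigma}\circ M$, with the canonical coordinates $u_i(\sigma)$. The composition $e^{-u_i(\sigma)/z}\rho_{i,\sigma}\circ L_\sigma^{-1}$ does not depend on $\sigma$. Applying it to (\ref{Lef}) gives $e^{-u_i(\sigma)/z}r_i(z,1)=e^{-W_i/z}I_i$.
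\end{proof}

\subsection{A family of graph sums}

For a parameter $\delta$ put $n=\pt-\delta\one$ and $h=(Gn,\one)$. Define
\[
r_i^\delta(z,v)=Y_i\Big(v-\frac z\kappa\,(\one,v)\,n\Big),\qquad \eta=\frac{(\cdot,\cdot)}\kappa,\qquad \zeta=\frac{u\one+c_1}\kappa .
\]
Then $r_i^\delta(z,\zeta)=I_i$ and $r_i^\delta(z,\one)=DI_i$ for all $\delta$. Note that $\mu v=(\one,v)n-(n,v)\one$. If $\delta$ is a function of $u$, then (\ref{ODE}) gives
\begin{equation}\label{conn}
Dr^\delta(z,v)=r^\delta\Big(z,\ \kappa Gv+zBv-\frac{z^2}\kappa(\one,v)\big(\delta'+(Gn,n)\big)\one\Big),\qquad
Bv=(Gn,v)\one-(\one,v)Gn .
\end{equation}
The operator $B$ is skew, and we have $B\zeta=\zeta'$, $B\one=h\one$ and $\kappa G\zeta=\one$. Suppose that $\delta$ solves the Riccati equation
\begin{equation}\label{Ric}
\delta'=-(Gn,n).
\end{equation}
Then (b) applies in a frame of solutions of $v'=Bv$. In this frame $\zeta$ is constant, and so is $\one/\varpi$ if $\varpi'=-h\varpi$.

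\begin{lemma}\label{lemframe}
The maps $r^\delta$ satisfy (\ref{unit}) for all $\delta$. There is a solution $\delta_\infty\in\KK(\!(1/u)\!)$ of (\ref{Ric}) for which their graph sum is the CohFT of Lemma \ref{lemLap}. For this solution $h=-t''/t'$.
\end{lemma}

\begin{proof}
Since $(G\one,\one)=\sum(f_i,\one)^2/x_i\ne0$, the equation $h=-t''/t'$ defines $\delta_\infty$.

We obtain the maps $r_i$ of Lemma \ref{lemLap} by differentiating $e^{-W_i/z}I_i$. First derivatives in $t$ and in the Novikov variables give $Y_i(\one)$ and $Y_i(v)$ for $v\in H^2(R)$. By (\ref{conn}), the second derivative in $t$ gives $(t')^{-2}r_i^{\delta}\big(z,\kappa G\one+z(h+t''/t')\one\big)$. For $\delta=\delta_\infty$ the term with $z$ drops out. The vector $G\one$ has a nonzero component along $\pt$, so these vectors span $V$.

Hence $r$ and $r^{\delta_\infty}$ differ by a change of basis that does not depend on $z$. This implies (\ref{unit}) for $\delta_\infty$, and the form $\eta$ is found by setting $z=0$. It also implies (\ref{Ric}), since the quantum connection has no $z^2$ term. Finally, a change of $\delta$ composes $r^\delta$ with a map $v\mapsto v+cz(\one,v)\one$, which preserves (\ref{unit}).
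\end{proof}

Multiply the graph sum for $r^\delta$ by $\eu(\OO,\ve_1)\eu(\OO,\ve_2)$. Let $F_{g,k}(u,\delta)$ be its genus $g$ correlator with $k$ insertions of the vector $\one$, and put $F_g=F_{g,0}$. By (\ref{Yexp}), these are polynomials in $\delta$ with coefficients in $\KK[u,\prod x_i^{-1}]$. Let $\mathfrak D=\p_u-(Gn,n)\p_\delta$.

\begin{lemma}\label{lemHAE}
For $g\ge2$ we have
\begin{gather}
F_{g,1}=\mathfrak DF_g,\qquad F_{g-1,2}=(\mathfrak D+h)F_{g-1,1},\label{deriv}\\
\p_\delta F_g=-\frac{\ve_1\ve_2}2\Big(F_{g-1,2}+\sum_{k=1}^{g-1}F_{k,1}F_{g-k,1}\Big).\label{HAE}
\end{gather}
In genus one,
\begin{equation}\label{F11}
F_{1,1}=\frac h2-b_1\sum_i\frac1{x_i}.
\end{equation}
\end{lemma}

\begin{proof}
A formal solution of (\ref{Ric}) passes through a general point $(u,\delta)$, and (b) gives (\ref{deriv}) along it. The $\delta$-derivative of the edge term (\ref{edge}) is $-r_i(\psi,\one)\,r_j(\psi',\one)$, and the vertices do not depend on $\delta$. This gives (\ref{HAE}).

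By (\ref{Yexp}), $r_i(z,\one)/r_i(z,\zeta)=(\kappa/x_i)(1-z/\kappa+O(z^2))$. So the genus one vertex labeled $i$ contributes
\[
-\frac{\kappa}{24x_i}\Big(\frac1{\ve_1}+\frac1{\ve_2}+\frac2\kappa\Big)=-\frac{b_1}{x_i}.
\]
The loop at a genus zero vertex labeled $i$ contributes
\[
\frac{\kappa}{2x_i}E_{ii}(0,0)=\frac{(f_i,\one)(f_i,n)}{2x_i}-\frac12\rho_{i1}(f_i),
\]
where the factor $\gamma$ has been moved to the vertices. Summing over $i$ and using (\ref{trace}), we obtain (\ref{F11}).
\end{proof}

\begin{lemma}\label{lemloc}
For each $i$ there is a solution $\delta_i\in\KK[\![x_i]\!]$ of (\ref{Ric}) and a series $\Pi_i=(f_i,\one)x_i+O(x_i^2)$, both independent of $\ve_1$ and $\ve_2$, such that
\[
F_g(u,\delta_i)\in(-1)^{g-1}(2g-3)!\,b_g\,\Pi_i^{2-2g}+\KK[\![x_i]\!],\qquad g\ge2 .
\]
\end{lemma}

\begin{proof}
Put $\pi(v)=\sum_k\rho_{ik}(v)(-x_i)^k/k!$. This is the value of the first sum in (\ref{Yexp}) at $z=\infty$. By (\ref{ODE}), $\p_u\pi(v)=\pi(\mu Gv)$. Let $\delta_i=\pi(\pt)/\pi(\one)$, so that $\pi(n)=0$. Then
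\[
\pi(\one)\,\delta_i'=\pi(\mu Gn)=-(Gn,n)\,\pi(\one),
\]
which is (\ref{Ric}).

By (\ref{Yexp}), $\gamma(z/\kappa)^{-1}Y_i(v)\in\KK[\![x_i]\!]+\cN$ and $\gamma(z/\kappa)^{-1}I_i\in\cN$. Since $\pi(n)=0$, also $z\,\gamma(z/\kappa)^{-1}Y_i(n)\in\KK[\![x_i]\!]+\cN$. The other $x_j$ do not vanish at $x_i=0$. So $x_i=0$ is a conifold point of weight $\kappa$. From (\ref{Yexp}) we find $\Pi=\kappa^{-1/2}\Pi_i$ with $\Pi_i=\int_0^{x_i}\pi(\one)\,dx_i$. Now apply Proposition \ref{propgap}.
\end{proof}

\subsection{A residue identity}

We now compare the theories with the weights $(\ve_1,\ve_2)$ and $(\ve_1,-\ve_2)$, which we mark by $+$ and $-$. They have different values of $\kappa$. However, $G$, $h$, $t$, $\delta_\infty$, $\delta_i$ and $\Pi_i$ are the same for both.

\begin{theorem}\label{thR}
If $c_1\cdot\beta=1$, then $N_{g,\beta}(\ve_1,-\ve_2)=-N_{g,\beta}(\ve_1,\ve_2)$ for all $g$.
\end{theorem}

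\begin{proof}
In genus zero, $\ve_1\ve_2N_{0,\beta}$ is a constant, so the claim holds. For $g\geq1$ put
\[
\nu_g=\sum_{c_1\cdot\beta=1}(N^+_{g,\beta}+N^-_{g,\beta})\,Q^\beta .
\]
We must show that $\nu_g=0$. At the point $te$ the class $\beta$ has the weight $e^{-t\,c_1\cdot\beta}$, and $e^{-t}=u^{-1}+O(u^{-3})$.

Since $b_1$ is odd in $\ve_2$, formula (\ref{F11}) gives $F^+_{1,1}+F^-_{1,1}=h$. At $\delta=\delta_\infty$ the left hand side has the coefficient $-\nu_1$ at $u^{-2}$. The right hand side is $-t''/t'=u^{-1}+O(u^{-3})$. Hence $\nu_1=0$.

For the higher genera put
\[
\Psi=\sum_{g\ge2}\hbar^{2g-2}(F_g^++F_g^-),\qquad \Phi^\pm=\sum_{g\ge1}\hbar^{2g-2}F^\pm_{g,1},\qquad
J=-\frac{\ve_1\ve_2\hbar^2}2\,(\Phi^+-\Phi^-)\,e^\Psi .
\]
Lemma \ref{lemHAE} gives $\Phi^++\Phi^-=h+\mathfrak D\Psi$ and
\[
\p_\delta\Psi=-\frac{\ve_1\ve_2\hbar^2}2\Big((\mathfrak D+h)(\Phi^+-\Phi^-)+(\Phi^+)^2-(\Phi^-)^2\Big).
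\]
Therefore $\p_\delta e^\Psi=(\mathfrak D+2h)J$. Since $\p_\delta(Gn,n)=-2h$, this means that the form
\[
\Omega=e^\Psi du+J\,\big(d\delta+(Gn,n)\,du\big)
\]
is closed.

At each order in $\hbar$, the form $\Omega$ is polynomial in $\delta$ with coefficients in $\KK[u,\prod x_i^{-1}]$. So it differs from $\Omega_0=\Omega|_{\delta=0}$ by the differential of such a polynomial. Thus the residue of $\Omega_0$ at any point equals the residue of the restriction of $\Omega$ to any Laurent series $\delta(u)$ at this point. If $\delta(u)$ solves (\ref{Ric}), this restriction is $e^\Psi du$.

At $x_i=0$ take $\delta=\delta_i$. By Lemma \ref{lemloc} the poles of $F_g^+$ and $F_g^-$ cancel, because $b_g$ is odd in $\ve_2$. So $\Omega_0$ has no residue at any finite point, and hence no residue at infinity.

At infinity take $\delta=\delta_\infty$. By Lemma \ref{lemframe},
\[
\Psi=\Psi_0+u^{-1}\sum_{g\ge2}\hbar^{2g-2}\nu_g+O(u^{-2}),
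\]
where $\Psi_0$ is the contribution of the classes with $c_1\cdot\beta=0$. The residue of $e^\Psi du$ is $-e^{\Psi_0}\sum\hbar^{2g-2}\nu_g$. Therefore all $\nu_g$ vanish.
\end{proof}

\section{K3 surfaces}\label{S5}

From now on $\ve_1+\ve_2+\ve_3=0$, and we put $\ve=\ve_1\ve_2\ve_3$. The reduced invariants of a K3 surface in a primitive class depend only on the square of this class. So we may assume that $S$ is elliptic with section $s$ and fiber $f$, and that $\beta_h=s+hf$. We use the same letters for a section and the fiber of $R$. Consider the series
\[
\mathsf K=\sum_{g,h\geq0}q^h\int_{[\M_g(S,s+hf)]^{\red}}\prod_{i=1}^3\eu(\OO,\ve_i),\qquad
\mathsf P=\sum_{g,h\geq0}q^hN_{g,s+hf}(\ve_1,\ve_2).
\]

\begin{lemma}\label{lemdeg}
We have $\mathsf P^2=\mathsf K\,\Theta(\ve_3)/\big(\Theta(\ve_1)\Theta(\ve_2)\big)$.
\end{lemma}

\begin{proof}
Let $E\subset R$ be a smooth fiber, and put
\[
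\mathsf A=\sum_{g,h}q^h\int_{[\M_g(R/E,\,s+hf)]^{\vir}}\prod_i\eu(\OO,\ve_i).
\]
Let $\mathsf C_j$ be the analogous series for $\PP^1\times E$ relative to $\{\infty\}\times E$, in the classes $(1,n)$, with two changes. We insert $p$ at the contact point, and we replace $\OO$ by $\OO(-1)$ in the $j$-th factor.

Translations identify the last relative moduli space with $\M^0\times E$. The projection to $E$ is the evaluation at the contact point, and both the virtual class and the Euler classes are pulled back from $\M^0$. So, without interior insertions, only $p$ at the contact point gives a nonzero answer. An interior insertion of the point class of $\PP^1\times E$, with $1$ at the contact point, gives $\mathsf C_j$ again. This follows by integrating over $E$ and applying the divisor equation.

In the degenerations below the two halves of a curve meet at a single node, with contact order one. The product of the three Euler classes then splits, with an extra factor $\ve$.

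First degenerate $S$ to $R\cup_ER$. By \cite{MPT}, the reduced class specializes to the sum of the products of the two relative virtual classes, with no insertion at the node. Hence $\mathsf K=\ve\mathsf A^2$.

Next degenerate $R$ to $R\cup_E(\PP^1\times E)$, and put the degree of $K_R=\OO(-f)$ on the second component. The degeneration formula \cite{Li} gives $\mathsf P=\ve\mathsf A\mathsf C_3$.

Finally, take the coefficient of $Q$ in Theorem \ref{thE} at $\ve_0=0$. Degenerate $\PP^1$ to two lines, each carrying one copy of $\OO(-1)$. We get $\ve\mathsf C_1\mathsf C_2=1/\Theta(\ve_3)$, and the same holds after any permutation of the indices. These three equations give $\ve\mathsf C_3^2=\Theta(\ve_3)/(\Theta(\ve_1)\Theta(\ve_2))$. It remains to note that $\mathsf P^2=\mathsf K\cdot\ve\mathsf C_3^2$.
\end{proof}

\begin{theorem}\label{thK3}
Formula (\ref{main}) holds for every K3 surface and all primitive effective classes $\beta_h$, $h\geq0$. For the rational elliptic surface,
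\[
\sum_{g,h\ge0}q^hN_{g,s+hf}(\ve_1,\ve_2)=\frac1{\Theta(\ve_1)\Theta(\ve_2)\prod_{n\ge1}(1-q^n)^{12}} .
\]
\end{theorem}

\begin{proof}
Put
\[
k(\ve_1,\ve_2)=\mathsf K\,\Theta(\ve_1)\Theta(\ve_2)\Theta(\ve_3)\in\mathbb Q[\![\ve_1,\ve_2,q]\!].
\]
This series is symmetric in the three weights. In particular, $k(\ve_1,\ve_2)=k(\ve_1,-\ve_1-\ve_2)$.

By Lemma \ref{lemdeg}, $k=\big(\mathsf P\,\Theta(\ve_1)\Theta(\ve_2)\big)^2$. Since $c_1\cdot(s+hf)=1$, Theorem \ref{thR} shows that $k(\ve_1,\ve_2)=k(\ve_1,-\ve_2)$.

Composing the two reflections, we obtain
\[
k(\ve_1,\ve_2)=k(\ve_1,\ve_1+\ve_2).
\]
Each homogeneous component of $k$ is a polynomial in the weights, so it cannot depend on $\ve_2$. By symmetry it does not depend on $\ve_1$ either. Hence $k$ equals its genus zero part, which is $q/\Delta$ by the Yau--Zaslow formula \cite{BL}. This proves (\ref{main}). The formula for $\mathsf P$ follows by taking the square root, whose sign is fixed by $N_{0,s}=1/(\ve_1\ve_2)$.
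\end{proof}

The second formula agrees with the elliptic genus of a single E-string \cite{KMV}.

\begin{remark}
Let $G_{2k}=-B_{2k}/(4k)+\sum_{n\ge1}\sigma_{2k-1}(n)q^n$. Then (\ref{main}) takes the form
\[
\sum_{g,h}q^{h-1}\int_{[\M_g(S,\beta_h)]^{\red}}\prod_{i=1}^3\Lambda^\vee_g(\ve_i)=\frac1\Delta\exp\Big(\sum_{k\ge1}\frac{2G_{2k}}{(2k)!}\big(\ve_1^{2k}+\ve_2^{2k}+\ve_3^{2k}\big)\Big).
\]
The first integrals that the Katz--Klemm--Vafa formula does not see appear in genus three. For the Chern character of the Hodge bundle $\mathbb E$, the coefficient of $(\ve_1\ve_2\ve_3)^2$ gives
\[
\sum_hq^{h-1}\int_{[\M_3(S,\beta_h)]^{\red}}\mathrm{ch}_3(\mathbb E)=-\frac{G_6}{720\,\Delta}.
\]
\end{remark}

\begin{remark}
The primitivity of $\beta_h$ is used in the degeneration, where every curve has degree one over the base of the elliptic fibration. We do not treat imprimitive classes here.
\end{remark}

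\end{document}
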